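\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{hyperref}
\usepackage{fullpage}

\newcounter{thm} \numberwithin{thm}{section}
\newtheorem{Theorem}[thm]{Theorem}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem{Conjecture}[thm]{Conjecture}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}[1]{\left(#1\right)}

\begin{document}

\baselineskip=17pt

\title{Positive Kernels and Isosceles Triangles in the Integer Grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\subset[1,N]^2$ be a set of $\delta N^2$ lattice points, with $\delta\geq N^{-2/9+\eps}$. We show that $A$ spans
\[\gg_\eps \delta^{3+\eps}N^4\log N\]
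non-degenerate isosceles triangles. Apart from the factor $\delta^\eps$, this is as many as a random set spans. In particular, a subset of the grid with no isosceles triangle has $O_\eps(N^{16/9+\eps})$ points.
\end{abstract}
\maketitle

\section{Introduction}
Let $A\subset[1,N]^2$ be a set of lattice points, and let $\delta=|A|/N^2$ be its density. We write
\[T(A)=|\{(a,b,c)\in A^3: |a-b|=|a-c|,\ a,b,c\text{ not collinear}\}|\]
for the number of labelled isosceles triangles in $A$. The set is called \emph{isosceles-free} if $|a-b|\neq|a-c|$ for all distinct $a,b,c\in A$. This means that $T(A)=0$ and that $A$ contains no three-term arithmetic progression. How large such a set can be is a question going back to Erd\H{o}s \cite[p.~120]{E}, who suggested the following.

\begin{Conjecture}\label{Conjecture}
There is a constant $c>0$ such that every isosceles-free set $A\subset[1,N]^2$ satisfies\footnote{The notations $X\ll Y$, $Y\gg X$ and $X=O(Y)$ all mean that $|X|\leq CY$ for a constant $C$. This constant may depend on the small positive number $\eps$ and on any subscript, but on nothing else.} $|A|\ll N^{2-c}$.
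\end{Conjecture}

The question came up again in the work of Ellenberg and Jain \cite{EJ} on recovering point configurations from comparisons of distances. It was studied computationally by Charton, Ellenberg, Wagner and Williamson \cite{CEWW}, whose data suggest that the largest isosceles-free sets have about $N$ points. Korsky \cite{K} recently constructed examples with $\gg N$ points. His paper also gives a history of the problem, and records Conjecture \ref{Conjecture} as open.

The upper bounds in the literature are all of the form $N^{2-o(1)}$. Each row of an isosceles-free set is free of progressions, so the theorem of Kelley and Meka \cite{KM} saves a factor $\exp((\log N)^c)$. The best bound is due to Croot, Mao, Pohoata, Sheffer and Yip \cite{CMPSY}, who used the splitting of $x^2+y^2$ modulo many small primes to prove
\[|A|\ll N^2\exp\lr{-c\frac{\log N}{\log\log N}}.\]

We prove that down to density $N^{-2/9+\eps}$, every set spans almost as many isosceles triangles as a random set does.

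\begin{Theorem}\label{MainTheorem}
Let $\eps>0$ and let $N$ be sufficiently large in terms of $\eps$. If $A\subset[1,N]^2$ is a set of lattice points of density $\delta\geq N^{-2/9+\eps}$, then
\[T(A)\gg\delta^{3+\eps}N^4\log N.\]
\end{Theorem}

Some comments on the statement and its proof are in order.

The lower bound is best possible up to the factor $\delta^\eps$. The whole grid spans $O(N^4\log N)$ isosceles triangles (see the proof of \cite[Proposition A.1]{CEWW}), so a random subset of density $\delta$ spans $O(\delta^3N^4\log N)$ on average. We do not claim that the range of $\delta$ is best possible.

The proof uses no bound for Roth's theorem and no density increment. We express a weighted count of triangles as a trilinear form in the Fourier transform of $A$. Its kernel $K$ counts short vectors in a lattice of rank four, as in Davenport's treatment of Weyl sums \cite{D}. We compare $K$ with a second kernel $P$, which counts \emph{planes} of small determinant in the same lattice. Counting planes by their Pl\"ucker coordinates is classical; see \cite{S}, and \cite{CP} for the connection with Eisenstein series. Here the Pl\"ucker relation turns out to say that two norms are congruent to a modulus $q$. Thus $P$ is a sum of collision counts over all moduli, prime or composite, and each of them is positive by Cauchy--Schwarz. Sums of this kind appear in Hanson's variant \cite{H} of the larger sieve of Gallagher \cite{G}, and collisions of norms also drive the argument of \cite{CMPSY}. Positivity gives the right lower bound for the contribution of $P$, however irregularly $A$ is distributed. The difference $K-P$ is small and has sparse support, and we estimate its contribution with the divisor bound.

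The first consequence of Theorem \ref{MainTheorem} is that Conjecture \ref{Conjecture} holds for every $c<2/9$, even if arithmetic progressions are permitted.

\begin{Corollary}\label{Free}
If $A\subset[1,N]^2$ is a set of lattice points spanning no isosceles triangle of positive area, then
\[|A|\ll N^{16/9+\eps}.\]
\end{Corollary}
\begin{proof}
We have $T(A)=0$, so for large $N$ Theorem \ref{MainTheorem} forces $\delta<N^{-2/9+\eps}$.
\end{proof}

The true order of the largest such set, which lies between $N$ and $N^{16/9+\eps}$, remains unknown.

Erd\H{o}s considered the grid in connection with a question of Riddell: how large an isosceles-free subset can be found in every set of $n$ points in the plane? Lee, Pohoata and Zhu \cite{LPZ} showed that the answer is $O(n^{1-c})$ for some $c>0$, using point sets built from number fields. The ordinary grid gives an explicit exponent.

\begin{Corollary}
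For every $n$ there is a set of $n$ points in the plane whose isosceles-free subsets all have $O(n^{8/9+\eps})$ points.
\end{Corollary}
\begin{proof}
Take any $n$ points of the grid of side $\lceil\sqrt n\rceil$ and apply Corollary \ref{Free}.
\end{proof}

\section{Lemmas and Proofs}
We identify $\ZZ^2$ with $\ZZ[i]$. Let $\TT=\CC/\ZZ[i]$, with Haar probability measure $\nu$, and let $\|\theta\|$ be the distance from $\theta$ to $\ZZ[i]$. Put $e(z)=\exp(2\pi i\operatorname{Re}z)$, and put $g(x)=\exp(-\pi|x|^2)$ for $x$ in any Euclidean space. For $V>0$ and $\theta\in\CC$, Poisson summation gives
\begin{equation}\label{Poisson}
\sum_{w\in\ZZ[i]}g(V(\theta-w))=\frac1{V^2}\sum_{z\in\ZZ[i]}g(z/V)e(\theta z).
\end{equation}
Consequently, for any non-zero $\gamma\in\ZZ[i]$,
\begin{equation}\label{Mean}
\int_\TT\sum_{w\in\ZZ[i]}g(V(\gamma\xi+\theta-w))\,d\xi=\frac1{V^2}.
\end{equation}
Comparison with an integral shows that, uniformly for $V>0$ and $s\in\RR$,
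\begin{equation}\label{Line}
\sum_{j\in\ZZ}g((j+s)/V)=V+O(1),\qquad \sum_{j\neq0}g(j/V)\leq V.
\end{equation}
We need two facts from the geometry of numbers. A lattice of rank two whose non-zero vectors have length at least $\lambda$ has determinant at least $\frac{\sqrt3}2\lambda^2$. A lattice of rank three with successive minima $\mu_1,\mu_2,\mu_3$ has $O(\prod_j(1+X/\mu_j))$ vectors of length at most $X$; see \cite{He}.

Throughout, $N$ is large, $A$ is non-empty, and
\[L=\log N,\qquad N^{1/4}\leq R\leq N^{1/3}/L^2,\qquad D=R^2.\]
Let $F(\xi)=\sum_{a\in A}e(-\xi a)$. For a bounded measurable function $k$ on $\TT^2$, define
\[\Lambda(k)=\iint_{\TT^2}k(\xi,\eta)F(\xi)\overline{F(\eta)}\,\overline{F(\xi-\eta)}\,d\xi\,d\eta.\]
Writing $F_a(\xi)=F(\xi)e(\xi a)$ and expanding the last factor, we have
\begin{equation}\label{Apex}
\Lambda(k)=\sum_{a\in A}\iint_{\TT^2}k(\xi,\eta)F_a(\xi)\overline{F_a(\eta)}\,d\xi\,d\eta.
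\end{equation}

To a point $(\xi,\eta)\in\TT^2$ we attach the lattice
\[\Gamma=\Gamma(\xi,\eta)=\{(\alpha,N(\alpha\xi-\bar\alpha\eta-w)):\alpha,w\in\ZZ[i]\}\subset\CC^2.\]
It has rank four and determinant $N^2$. Let $\lambda=\lambda(\xi,\eta)\geq1$ be the length of its shortest non-zero vector. We call $\alpha$ the \emph{base} of the vector displayed above, and call a non-zero vector \emph{vertical} if its base is zero. A \emph{plane} is a sublattice of rank two which contains every point of $\Gamma$ in its real span.

Let $\cG$ be the set of Gaussian integers whose real and imaginary parts are both non-zero. Our two kernels are
\[K(\xi,\eta)=\frac1{R^2}\sum_{\substack{v\in\Gamma\\ \text{base in }\cG}}g(v/R),\qquad
P(\xi,\eta)=\frac1D\sum_{\Pi}\sum_{j\in\ZZ\setminus\{0\}}g\lr{\frac{j\det\Pi}D},\]
where $\Pi$ runs over the planes of $\Gamma$ which have no vertical vector. The first kernel counts triangles.

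\begin{Lemma}\label{Count}
Let $t(x,y)$ be the number of $a\in A$ with $a+x\in A$ and $a+y\in A$. Then
\[\Lambda(K)=\frac1{N^2}\sum_{\alpha\in\cG}\sum_{z\in\ZZ[i]}g(\alpha/R)g(Rz/N)\,t(\alpha z,\bar\alpha z).\]
\end{Lemma}
\begin{proof}
By (\ref{Poisson}) with $V=N/R$,
\[K(\xi,\eta)=\frac1{N^2}\sum_{\alpha\in\cG}\sum_{z\in\ZZ[i]}g(\alpha/R)g(Rz/N)e(\xi\alpha z-\eta\bar\alpha z).\]
Insert this in (\ref{Apex}) and use $\int_\TT F_a(\xi)e(\xi x)\,d\xi=1_A(a+x)$.
\end{proof}

The second kernel can be written in terms of congruences. For a non-zero integer $q$, define an equivalence relation on $\frac12\ZZ[i]$ by
\[u\sim_q u'\quad\Longleftrightarrow\quad u-u'\in\ZZ[i]\ \text{ and }\ |u|^2-|u'|^2\in q\ZZ.\]

\begin{Lemma}\label{Plucker}
For $\xi,\eta\in\CC$ we have
\begin{equation}\label{Moduli}
P(\xi,\eta)=\frac1D\sum_{q\neq0}\ \sum_{u\sim_qu'}g(H/D),
\end{equation}
where $H=H(q,u,u')>0$ is given by
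\[H^2=q^2+2N^2|q\xi-u|^2+2N^2|q\eta-u'|^2+\frac{N^4}{q^2}\lr{|q\xi-u|^2-|q\eta-u'|^2}^2.\]
The terms of (\ref{Moduli}) correspond to the pairs $(\Pi,j)$ in the definition of $P$, with $H=|j|\det\Pi$.
\end{Lemma}
\begin{proof}
Use $(\alpha,w)\in\ZZ^2\times\ZZ^2$ as coordinates on $\Gamma$. The planes with no vertical vector are then exactly the sets of integer points on the graphs of rational $2\times2$ matrices. Let $(\alpha_1,w_1),(\alpha_2,w_2)$ be a basis of such a plane $\Pi$. Let $X$ be the matrix with columns $\alpha_1,\alpha_2$ and $Y$ the matrix with columns $w_1,w_2$. The matrix belonging to $\Pi$ is $U_0/q_0$, where $q_0=\det X$ and $U_0=Y\operatorname{adj}X$.

Up to sign, the six $2\times2$ minors of the basis are $q_0$, the four entries of $U_0$, and $\det Y=\det U_0/q_0$. They have no common factor, because $\Pi$ contains all the integer points in its span. It follows that the pairs $(q,U)$, with $q$ a non-zero integer and $U$ an integer matrix, for which
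\[U/q=U_0/q_0\quad\text{and}\quad q\mid\det U\]
are precisely the pairs $(jq_0,jU_0)$ with $j\in\ZZ\setminus\{0\}$. So the pairs $(\Pi,j)$ are in bijection with all the pairs $(q,U)$ having $q\neq0$ and $q\mid\det U$.

Let $C$ be the matrix of the real-linear map $\alpha\mapsto\alpha\xi-\bar\alpha\eta-U\alpha/q$. Then $\Pi$ is the image of $X\ZZ^2$ under $\alpha\mapsto(\alpha,NC\alpha)$, whence
\[(j\det\Pi)^2=q^2\det(I+N^2C^TC)=q^2\lr{1+N^2\operatorname{tr}(C^TC)+N^4(\det C)^2}.\]
Every real-linear map of $\CC$ has the form $\alpha\mapsto\alpha u-\bar\alpha u'$ for unique $u,u'\in\CC$. This map sends $1$ to $u-u'$ and $i$ to $i(u+u')$. Its determinant is therefore $|u|^2-|u'|^2$, and the squares of its entries sum to $2|u|^2+2|u'|^2$. It has integer entries if and only if $u,u'\in\frac12\ZZ[i]$ and $u-u'\in\ZZ[i]$. Applied to $U$, these remarks turn the conditions on $(q,U)$ into $u\sim_qu'$. Applied to $C$, they give $|j|\det\Pi=H$.
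\end{proof}

There are $O(X^4)$ vectors of $\Gamma$ of length at most $X$, and $O(X^5)$ triples $(q,u,u')$ with $H\leq X$, for any $X\geq1$. So both kernels are given by uniformly convergent series. Since $g(L)$ is smaller than any fixed power of $1/N$, the terms of $K$ with $|v|>RL$ and the terms of $P$ with $H>DL$ contribute $O(N^{-10})$ in total. We refer to these terms as the \emph{tails}.

The next lemma supplies the main term. It uses both that $P$ is a positive semidefinite kernel and that its values are non-negative.

\begin{Lemma}\label{Positive}
We have $\Lambda(P)\gg|A|^3/N^4$.
\end{Lemma}
\begin{proof}
Represent $\TT$ by the unit square centred at the origin. For a class $\cC$ of the relation $\sim_q$ and a real number $s$, let
\[\kappa_{q,\cC,s}(\xi)=\sum_{u\in\cC}g\lr{\frac{\sqrt2N(q\xi-u)}D}e\lr{\frac{sN^2|q\xi-u|^2}{qD}}.\]
We apply the identity $g(x)=\int_\RR g(s)e(sx)\,ds$ to the factor of $g(H/D)$ which comes from the last term of $H^2$. By (\ref{Moduli}), for any bounded $\Phi$ the quantity
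\[\cB(\Phi)=\iint_{\TT^2}P(\xi,\eta)\Phi(\xi)\overline{\Phi(\eta)}\,d\xi\,d\eta\]
is equal to
\[\frac1D\sum_{q\neq0}g(q/D)\sum_{\cC}\int_\RR g(s)\left|\int_\TT\Phi(\xi)\kappa_{q,\cC,s}(\xi)\,d\xi\right|^2ds.\]
Now $\sum_{a\in A}F_a=|F|^2$, so (\ref{Apex}) and Cauchy--Schwarz give
\[\Lambda(P)=\sum_{a\in A}\cB(F_a)\geq\frac{\cB(|F|^2)}{|A|}=\frac1{|A|}\iint_{\TT^2}P(\xi,\eta)|F(\xi)|^2|F(\eta)|^2\,d\xi\,d\eta.\]
The integrand is non-negative, and we keep only the region $|\xi|,|\eta|\leq1/(10N)$, which has measure $\gg N^{-4}$. There $|F(\xi)|$ and $|F(\eta)|$ are at least $|A|/2$. Also $H(q,0,0)\leq2|q|$ there, so
\[P(\xi,\eta)\geq\frac1D\sum_{q\neq0}g(2q/D)\gg1.\qedhere\]
\end{proof}

To compare the kernels, we will show that both are governed by a single plane of $\Gamma$. This rests on the following observation.

\begin{Lemma}\label{Determinant}
A sublattice of $\Gamma$ which contains a vertical vector has determinant at least $N$. This applies to every sublattice of rank three, and to every sublattice of rank two whose bases are all real or all purely imaginary.
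\end{Lemma}
\begin{proof}
Let $\Delta$ be the sublattice, let $\Delta_0$ consist of its vectors with base zero, and let $\Delta_1\subset\ZZ[i]$ be the lattice of its bases. Then $\det\Delta$ is $\det\Delta_0$ times the determinant of the projection of $\Delta$ orthogonally to $\Delta_0$. This projection does not alter bases, and passing to the base does not increase volumes. Hence $\det\Delta\geq\det\Delta_0\det\Delta_1$. We have $\det\Delta_1\geq1$, and $\det\Delta_0\geq N$ because $\Delta_0$ is a non-zero sublattice of $\{0\}\times N\ZZ[i]$. In the cases listed, $\Delta_1$ has smaller rank than $\Delta$, so $\Delta$ does contain a vertical vector.
\end{proof}

\begin{Lemma}\label{Comparison}
If $\lambda>RL$ then $|K-P|\ll N^{-10}$. If $\lambda\leq RL$ then
\[|K-P|\ll\frac L{R\lambda}.\]
\end{Lemma}
\begin{proof}
If $\lambda>RL$, every plane has determinant at least $\frac{\sqrt3}2\lambda^2>DL$, and both kernels consist only of their tails.

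Suppose that $\lambda\leq RL$. Let $v$ be a shortest non-zero vector of $\Gamma$, and let $\Gamma'$ be the projection of $\Gamma$ orthogonally to $v$. The planes containing $v$ correspond to the pairs $\pm y$ of primitive vectors of $\Gamma'$, and the plane belonging to $y$ has determinant $\lambda|y|$. Let $\mu_1\leq\mu_2\leq\mu_3$ be the successive minima of $\Gamma'$, and let $\Pi_0$ be the plane belonging to a vector of length $\mu_1$. Then
\begin{equation}\label{Minima}
\mu_1\gg\lambda,\qquad\lambda\mu_1\mu_2\geq N,\qquad\lambda\mu_1\mu_2\mu_3\geq N^2.
\end{equation}
These follow in turn from $\det\Pi_0\gg\lambda^2$, from Lemma \ref{Determinant}, and from $\det\Gamma=N^2$. We claim that each of $K$ and $P$ is equal to
\begin{equation}\label{Common}
\frac1{\lambda\mu_1}+O\lr{\frac L{R\lambda}}.
\end{equation}
The error term here is at least of order $1/D$, so the tails may be discarded or restored at will.

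Consider $K$ first. By (\ref{Minima}) we have $\mu_2\geq(N/\lambda)^{1/2}>RL$, so all vectors of $\Gamma$ of length at most $RL$ lie in $\Pi_0$. The points of $\Pi_0$ lie on parallel lines at distance $\mu_1$ apart, with spacing $\lambda$ along each line. Two applications of (\ref{Line}) give
\[\sum_{x\in\Pi_0}g(x/R)=\lr{\frac R{\mu_1}+O(1)}\lr{\frac R\lambda+O(1)}=\frac{R^2}{\lambda\mu_1}+O\lr{\frac{RL}\lambda}.\]
We must remove the vectors whose base is not in $\cG$. Since $(RL)^2<N$, Lemma \ref{Determinant} shows that the vectors of length at most $RL$ with real base lie on one line through the origin. By (\ref{Line}) they contribute $O(1+R/\lambda)$ to the sum. The same is true of those with purely imaginary base. Dividing by $R^2$ proves the claim for $K$.

Now consider $P$. By (\ref{Line}), the contribution of a plane $\Pi$ is $1/\det\Pi+O(1/D)$, and is at most $1/\det\Pi$. Only planes with $\det\Pi\leq DL$ matter, and these have no vertical vector by Lemma \ref{Determinant}. If $\Pi_0$ is among them, it contributes $1/(\lambda\mu_1)+O(1/D)$. If it is not, then $1/(\lambda\mu_1)\leq1/D$. It remains to bound the contribution of the other planes with $\det\Pi\leq DL$.

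Each of them contains $v$, since otherwise $\Pi$ and $v$ would generate a lattice of rank three and determinant at most $R^3L^2<N$. So they belong to vectors $y\in\Gamma'$ with $\mu_2\leq|y|\leq DL/\lambda$. For $\mu_2\leq X\leq N$, the number of $y\in\Gamma'$ with $|y|\leq X$ is
\[\ll\frac{X^2}{\mu_1\mu_2}\lr{1+\frac X{\mu_3}}\ll\frac{\lambda X^2}N\]
by (\ref{Minima}). Summing over dyadic ranges of $|y|$, we find that these planes contribute at most
\[\sum_{\mu_2\leq|y|\leq DL/\lambda}\frac1{\lambda|y|}\ll\frac{DL}{\lambda N}\leq\frac1{R\lambda}.\]
Thus $P$ is also given by (\ref{Common}).
\end{proof}

The set on which $\lambda$ is small can be viewed as a bipartite graph between two copies of $\TT$. The divisor bound shows that this graph is an expander.

\begin{Lemma}\label{Expansion}
Let $1\leq Q\leq N$, let $S$ be a set of Gaussian integers $\alpha$ with $0<|\alpha|\leq Q$, and put
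\[E=\{(\xi,\eta)\in\TT^2:\|\alpha\xi-\bar\alpha\eta\|\leq Q/N\text{ for some }\alpha\in S\}.\]
Then for measurable sets $X,Y\subset\TT$,
\[\iint_{X\times Y}1_E\,d\xi\,d\eta\ll\frac{Q^2}{N^2}\lr{|S|\nu(X)\nu(Y)+N^\eps\sqrt{\nu(X)\nu(Y)}}.\]
\end{Lemma}
\begin{proof}
Let $\phi(x)=\int_Xe(\xi x)\,d\xi$ and $\psi(x)=\int_Ye(-\eta x)\,d\eta$. We have
\[1_E(\xi,\eta)\ll\sum_{\alpha\in S}\sum_{w\in\ZZ[i]}g\lr{N(\alpha\xi-\bar\alpha\eta-w)/Q},\]
so by (\ref{Poisson}) the integral is
\[\ll\frac{Q^2}{N^2}\sum_{\alpha\in S}\sum_{z\in\ZZ[i]}g(Qz/N)|\phi(\alpha z)||\psi(\bar\alpha z)|.\]
The terms with $z=0$ sum to $|S|\nu(X)\nu(Y)$. A non-zero Gaussian integer $x$ has $O(|x|^\eps)$ factorizations $x=\alpha z$, and $g(Qz/N)\leq g(x/N)$ for those with $\alpha\in S$. By Parseval's identity,
\[\sum_{\alpha\in S}\sum_{z\neq0}g(Qz/N)|\phi(\alpha z)|^2\ll\sum_{x\neq0}|x|^\eps g(x/N)|\phi(x)|^2\ll N^\eps\nu(X).\]
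The analogous bound holds for $\psi$, and Cauchy--Schwarz finishes the proof.
\end{proof}

\begin{Corollary}\label{Trilinear}
Let $Q$, $S$ and $E$ be as in Lemma \ref{Expansion}. Let $k:\TT^2\to[0,1]$ be a measurable function which vanishes outside $E$ and satisfies
\[\int_\TT k(\xi,\xi-\zeta)\,d\xi\leq M\]
for every $\zeta\in\TT$. Then
\[\iint_{\TT^2}k(\xi,\eta)|F(\xi)F(\eta)F(\xi-\eta)|\,d\xi\,d\eta\ll N^\eps|A|^{3/2}\frac QN\lr{1+\sqrt{|S|M}}.\]
\end{Corollary}
\begin{proof}
For measurable sets $X,Y,Z\subset\TT$, let
\[I=\iint_{\TT^2}k(\xi,\eta)1_X(\xi)1_Y(\eta)1_Z(\xi-\eta)\,d\xi\,d\eta.\]
Integrating first with $\xi-\eta$ held fixed gives the two bounds
\[I\leq M\nu(Z),\qquad I\leq\nu(Z)\sqrt{\nu(X)\nu(Y)}.\]
Lemma \ref{Expansion} gives a third bound for $I$. Multiply it by $I$, and use the first bound above in its first term and the second bound in its second term. This yields
\begin{equation}\label{Restricted}
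I^2\ll\frac{Q^2}{N^2}\lr{|S|M+N^\eps}\nu(X)\nu(Y)\nu(Z).
\end{equation}
Let $X_0=\TT$, and for $j\geq1$ let $X_j$ be the set where $|F|>2^{j-1}|A|^{1/2}$. Then
\[|F|\leq|A|^{1/2}\sum_{j\geq0}2^j1_{X_j}.\]
Parseval's identity gives $\nu(X_j)\leq4^{1-j}$, and only $O(L)$ of the sets $X_j$ are non-empty. The corollary follows on applying (\ref{Restricted}) to each of the $O(L^3)$ triples of these sets.
\end{proof}

\begin{Lemma}\label{Error}
We have
\[|\Lambda(K)-\Lambda(P)|\ll\frac{N^\eps|A|^{3/2}}{RN}.\]
\end{Lemma}
\begin{proof}
By Lemma \ref{Comparison}, the region where $\lambda>RL$ contributes $O(N^{-10}|A|^3)=O(N^{-4})$ to $\Lambda(K-P)$. We divide the rest of $\TT^2$ into $O(L)$ regions on which $Q/2<\lambda\leq Q$, where $Q$ is a power of two and $1\leq Q\leq2RL$. On such a region the base $\alpha$ of any shortest vector satisfies $0<|\alpha|\leq Q$ and $\|\alpha\xi-\bar\alpha\eta\|\leq Q/N$. Let $\Omega_1$ be the part of the region where some shortest vector has a non-real base, and let $\Omega_2$ be the remaining part. By Lemma \ref{Comparison} there is an absolute constant $c>0$ such that the functions
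\[k_j=\frac{cRQ}L|K-P|\,1_{\Omega_j}\qquad(j=1,2)\]
are bounded by $1$. We shall check that Corollary \ref{Trilinear} applies to each of them with $|S|M\ll1$. Each $\Omega_j$ then contributes $O(LN^\eps|A|^{3/2}/(RN))$, which proves the lemma since $\eps$ is arbitrary.

For $k_1$, let $S$ consist of the non-real Gaussian integers of modulus at most $Q$. For $\alpha\in S$, the map
\[\xi\mapsto\alpha\xi-\bar\alpha(\xi-\zeta)=(\alpha-\bar\alpha)\xi+\bar\alpha\zeta\]
preserves $\nu$. Since $k_1\leq1_E$, we can take $M\ll|S|Q^2/N^2$, and then $|S|M\ll Q^6/N^2\ll1$.

For $k_2$, let $S$ consist of the non-zero rational integers of modulus at most $Q$. This time we use $|K-P|\leq K+P$. Fix $\zeta$. The elements of $\cG$ are not real, so (\ref{Mean}) gives
\begin{equation}\label{MarginalK}
\int_\TT K(\xi,\xi-\zeta)\,d\xi=\frac1{N^2}\sum_{\alpha\in\cG}g(\alpha/R)\ll\frac{R^2}{N^2}.
\end{equation}
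The vectors of $\Gamma(\xi,\xi-\zeta)$ with real base form the lattice
\[\Delta=\{(q,N(q\zeta-w)):q\in\ZZ,\ w\in\ZZ[i]\},\]
which does not depend on $\xi$. We may assume that $k_2(\xi,\xi-\zeta)\neq0$ for some $\xi$. Then $\Delta$ has a primitive vector $v$ with $Q/2<|v|\leq Q$.

Consider a term of (\ref{Moduli}), at any point $(\xi,\eta)$ with $\eta=\xi-\zeta$, for which $H\leq DL$. Put $w=u-u'$. Since $q\zeta-w=(q\xi-u)-(q\eta-u')$, the vector $(q,N(q\zeta-w))\in\Delta$ has length at most $H$. As $QDL<N$, Lemma \ref{Determinant} shows that it is an integer multiple of $v$. So $(q,w)$ lies in a set of size $O(DL/Q)$ which is independent of $\xi$. For each such pair, (\ref{Mean}) gives
\[\int_\TT\sum_{u\in\frac12\ZZ[i]}g\lr{\frac{\sqrt2N(q\xi-u)}D}d\xi=\frac{2D^2}{N^2}.\]
Allowing for the tail, we obtain
\begin{equation}\label{MarginalP}
\int_\TT P(\xi,\xi-\zeta)\,d\xi\ll\frac1D\cdot\frac{DL}Q\cdot\frac{D^2}{N^2}+N^{-10}\ll\frac{LR^4}{QN^2}.
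\end{equation}
By (\ref{MarginalK}), (\ref{MarginalP}) and $Q\leq R^2$, we can take $M\ll R^5/N^2$. Then $|S|M\ll LR^6/N^2\ll1$, as required.
\end{proof}

Lemma \ref{Count} counts triangles with weights. Our last lemma shows that these weights are rarely large, even after summing over $R$. For non-zero $x,y\in\ZZ[i]$, let
\[W(x,y)=\sum_{j\geq0}\ \sum_{\substack{\alpha\in\cG,\ z\in\ZZ[i]\\ \alpha z=x,\ \bar\alpha z=y}}g(\alpha/2^j)\,g(2^jz/N).\]

\begin{Lemma}\label{Weights}
For every integer $p\geq1$,
\[\sum_{0<|x|\leq2N}\ \sum_{y\neq0}W(x,y)^p\ll_pN^2\log N.\]
\end{Lemma}
\begin{proof}
If $W(x,y)\neq0$, we can write $x=d\alpha_0z_0$ and $y=d\bar\alpha_0z_0$, where $d$ is a positive integer and each of $\alpha_0$, $z_0$ has coprime real and imaginary parts. The ratio $x/y=\alpha/\bar\alpha$ determines $\alpha$ up to a real factor. So the pairs $(\alpha,z)$ occurring in $W(x,y)$ are the pairs $(r\alpha_0,dz_0/r)$ with $r$ an integer dividing $d$. There are $2\tau(d)$ of them, where $\tau$ is the divisor function. For each pair,
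\[\sum_{j\geq0}g(\alpha/2^j)g(2^jz/N)\ll\sum_{j\geq0}\min\lr{1,\frac{2^j}{|\alpha|},\frac N{2^j|z|}}\ll\log\frac{4N}{|x|}.\]
For $X\geq1$ there are $O(X^2\log2X)$ pairs of Gaussian integers with $0<|\alpha_0z_0|\leq X$. Splitting dyadically according to $|\alpha_0z_0|$, we see that the sum in the lemma is
\[\ll_p\sum_{d\leq2N}\tau(d)^p\sum_{0<|\alpha_0z_0|\leq2N/d}\lr{\log\frac{4N}{d|\alpha_0z_0|}}^p\ll_pN^2\log N\sum_{d\geq1}\frac{\tau(d)^p}{d^2}.\]
The last series converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
The theorem becomes stronger as $\eps$ decreases, so we may suppose that $\eps<1/12$. Let $R$ be a power of two with
\begin{equation}\label{Range}
N^{1/3-\eps}\leq R\leq N^{1/3}/L^2.
\end{equation}
Then $\delta^{3/2}R\geq N^{\eps/2}$. Lemma \ref{Positive} gives $\Lambda(P)\gg\delta^3N^2$, while Lemma \ref{Error}, with $\eps/4$ in place of $\eps$, gives
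\[|\Lambda(K)-\Lambda(P)|\ll\frac{\delta^{3/2}N^{2+\eps/4}}R\leq\delta^3N^{2-\eps/4}.\]
For large $N$ it follows that $\Lambda(K)\gg\delta^3N^2$. By Lemma \ref{Count},
\[\sum_{\alpha\in\cG}\sum_{z\in\ZZ[i]}g(\alpha/R)g(Rz/N)\,t(\alpha z,\bar\alpha z)\gg\delta^3N^4.\]
The terms with $z=0$ contribute $O(R^2|A|)=O(N^{8/3})$, and $\delta^3N^4\geq N^{10/3}$, so they can be dropped. There are $\gg\log N$ powers of two in the range (\ref{Range}). Summing over them gives
\[\sum_{x,y\neq0}W(x,y)t(x,y)\gg\delta^3N^4\log N.\]

If $W(x,y)\neq0$ then $x/y=\alpha/\bar\alpha$ for some $\alpha\in\cG$, so $|x|=|y|$ and $x\neq\pm y$. The points $a$, $a+x$, $a+y$ then form a non-degenerate isosceles triangle with apex $a$. Hence the sum of $t(x,y)$ over these pairs $(x,y)$ is at most $T(A)$. Moreover $t(x,y)\leq N^2$, and $t(x,y)=0$ when $|x|>2N$. For any integer $p\geq2$, H\"older's inequality and Lemma \ref{Weights} now give
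\[\delta^3N^4\log N\ll_pT(A)^{1-1/p}\lr{N^4\log N}^{1/p}.\]
This says that
\[T(A)\gg_p\delta^{3+3/(p-1)}N^4\log N,\]
and the theorem follows on taking $p=1+\lceil3/\eps\rceil$.
\end{proof}

\end{document}
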